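\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,bm,enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cS}{\mathcal S}
\newcommand{\Sc}{\operatorname{Sc}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\CP}{\mathbb{CP}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title{Conformal infinities without Einstein fillings}
\author{Claude}
\date{Autonomous unpublished manuscript}

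\begin{abstract}
We show that in every dimension $n\geq 33$ the $n$-sphere carries an open set of conformal classes, of positive scalar curvature, that are not the conformal infinity of any Poincar\'e--Einstein manifold. No assumption is made on the topology of the filling. The obstruction is local: there are conformal structures on the $n$-ball that do not occur as a region in any such conformal infinity. Hence every closed manifold of dimension at least $33$ has conformal classes without a filling. In each dimension $n\geq3$ we give explicit examples on products that bound. The main tool is a sharp inequality, which uses a subsolution of the singular Yamabe problem on a boundary region to locate the region that it encloses in the interior. It implies that slowly varying maps on a boundary of positive scalar curvature extend over every filling.
\end{abstract}

\maketitle
\tableofcontents

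\section{Introduction}

The renormalized volume of a Poincar\'e--Einstein manifold is a global quantity, while the divergences and the anomaly that accompany it are computed from the conformal infinity alone~\cite{HS,Gra}. Gover and Waldron~\cite{GW} extended this theory to a region $\Sigma$ of the conformal infinity, and to the part of the interior enclosed by $\Sigma$ and a minimal hypersurface spanning $\partial\Sigma$. Their anomaly uses only formal solutions of the Einstein and minimal surface equations, so it makes sense whether or not $\Sigma$ lies on the boundary of an Einstein manifold. The finite part of the volume, studied further in~\cite{GMT}, needs an actual filling. Two questions arise. How does the geometry of $\Sigma$ constrain the region it encloses? And does every $\Sigma$ occur?

The second question is a local form of the basic existence problem of the subject, which asks whether a given conformal manifold is the conformal infinity of a complete Einstein manifold. The AdS/CFT prescription~\cite{Witten} sums over such fillings, of all topologies. There is always an Einstein metric on a collar~\cite{FG,GS}, and classes near the round sphere have fillings on the ball~\cite{GL91}. In the other direction, a manifold that does not bound has no filling, and a disconnected manifold with a component of positive scalar curvature has no connected filling~\cite{WY,CG}. Gursky and Han~\cite{GH} found conformal classes on $S^7$ that cannot be filled on the ball $B^8$, and Gursky, Han and Stolz~\cite{GHS} extended this to an obstruction for spin fillings. These results use the Dirac operator of the filling. They leave open the possibility that every conformal class on a sphere is filled by \emph{some} manifold.

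\medskip

We show that this is false. For $n\geq33$ there is an open set of conformal classes on $S^n$, of positive scalar curvature, with no Poincar\'e--Einstein filling of any topology. In fact there is an open set of conformal structures on the closed $n$-ball which do not embed in the conformal infinity of any Poincar\'e--Einstein manifold; see Theorem~\ref{ball}. In every dimension $n\geq 3$ we also obtain simple examples on connected manifolds that bound, such as $\RP^2\times S^{n-2}$ with a large second factor; see Corollary~\ref{products}. We know of no earlier example of an open set of conformal classes, on a connected null-cobordant manifold, for which all fillings are excluded.

These results come from an answer to the first question. The calculus of~\cite{GW} is organized around a defining density $\bm\sigma$ and its $\cS$-curvature, the condition $\cS=1$ being the singular Yamabe problem. We apply these notions on the conformal infinity itself. Theorem~\ref{separation} states that if $\cS\leq1$, then the horoballs determined by $\bm\sigma$ on the two sides of its zero locus are disjoint, and avoid any minimal hypersurface spanning it. This holds in every filling, and it is sharp for hyperbolic space. It follows that a filling has no short cuts between distant parts of a boundary of positive scalar curvature. Slowly varying maps on such a boundary therefore extend over the filling (Theorem~\ref{extension}), and so are null-bordant. To reach the sphere, we construct a slowly varying map on $S^n$ that is not null-bordant.

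The second variation argument behind Theorem~\ref{separation} goes back to Frankel~\cite{Frankel}. Cai and Galloway~\cite{CG} used comparison geometry of this kind for whole components of a conformal infinity. What we add is its application to regions, with the error measured by the $\cS$-curvature. Theorem~\ref{extension} is in the spirit of Gromov's filling radius~\cite{Gromov}. The construction on the sphere combines Gromov--Lawson surgery~\cite{GrL}, Stolz's theorem~\cite{Stolz}, and the complex $V(1)$ of Adams, Smith and Toda~\cite{Adams,Smith,Toda}. The number $33$ comes from this last ingredient and we do not claim that it is optimal. Spheres of lower dimension are not treated here.

\section{Results}

Throughout $n\geq3$, and $\Delta=\operatorname{div}\nabla$. For a metric $g$ on an $n$-manifold we write $\Sc$ for the scalar curvature and put $J=\Sc/(2(n-1))$.

\begin{definition}
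Let $\overline M$ be a compact connected $(n+1)$-manifold with interior $M$ and nonempty boundary $X$. A metric $g_+$ on $M$ is \emph{Poincar\'e--Einstein} if $\Ric=-ng_+$ and, for a defining function $x$ of $X$, the metric $x^2g_+$ has a $C^2$ extension to $\overline M$. The induced conformal class $\bm c$ on $X$, which we assume to be smooth, is the \emph{conformal infinity}. We call $(M,g_+)$ a \emph{filling} of $(X,\bm c)$.
\end{definition}

\noindent
Neither $M$ nor $X$ is assumed orientable, and $X$ may be disconnected. By~\cite{GL91,CDLS,FG}, each $g\in\bm c$ determines a collar $X\times(0,2x_0)$, with coordinates $(z,x)$, on which
\begin{equation}\label{normal}
g_+=\frac{dx^2+g_x}{x^2}\,,\qquad \tfrac12\tr\big(g_x^{-1}\partial_xg_x\big)=-xJ+o(x)\,.
\end{equation}
Here the error is uniform on $X$, the tensor $\partial_xg_x$ is bounded, and $g_x\to g$ in $C^1$ as $x\to0$. Our proofs use only~\eqref{normal} and the inequality $\Ric\geq-ng_+$.

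\subsection*{Regions and their horoballs}

A weight one density $\bm\sigma=[g\,;\sigma]=[\Omega^2g\,;\Omega\sigma]$ on $X$ has the conformally invariant \emph{$\cS$-curvature}~\cite{Gover,GW}
\begin{equation}\label{S}
\cS(\sigma)=|d\sigma|^2-\tfrac2n\,\sigma\,(\Delta\sigma+J\sigma)\,.
\end{equation}
Where $\sigma\neq0$, the metric $g/\sigma^2$ has scalar curvature $-n(n-1)\cS(\sigma)$.

For $z\in X$ and $p\in M$ define the Busemann function
\[
b_z(p)=\lim_{x\to0}\big[\dist\big(p,(z,x)\big)+\log x\big]\,.
\]
The limit exists, because the bracket is bounded below and does not increase as $x$ decreases. To $\bm\sigma$ we attach two unions of horoballs,
\[
D_\pm=\bigcup_{\pm\sigma(z)>0}\big\{p\in M\,:\, e^{b_z(p)}<2|\sigma(z)|\big\}\,.
\]

\begin{theorem}\label{separation}
Let $(M,g_+)$ be a filling of $(X,\bm c)$, and let $\bm\sigma$ be a smooth weight one density on $X$ with $\cS(\sigma)\leq1$.
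\begin{enumerate}[(i)]
\item If $\sigma(z)>0>\sigma(w)$, then for all $p\in M$
\[
e^{b_z(p)+b_w(p)}\geq4\,\sigma(z)\,|\sigma(w)|\,.
\]
In particular $D_+\cap D_-=\emptyset$.
\item Let $Y\subset M$ be a properly embedded minimal hypersurface, without boundary, whose closure meets $X$ only in $\{\sigma\leq0\}$. Then $Y\cap D_+=\emptyset$.
\end{enumerate}
\end{theorem}

\noindent
The proof is in Section~\ref{sepsect}. For $\Sigma=\{\sigma\geq0\}$, part (ii) gives an inner bound, in terms of boundary data, for the minimally bounded regions of~\cite{GW}.

\subsection*{Extension of maps}

For a map $f:X\to\R^N$ and a unit vector $e\in\R^N$ we write $f_e=\langle f,e\rangle$.

\begin{theorem}\label{extension}
Let $(X,g)$ be closed, let $f:X\to\R^N$ be smooth, and let $\varepsilon>0$. Suppose that
\begin{enumerate}[(a)]
\item $\cS(f_e-c)\leq1$ for all unit vectors $e$ and all constants $c$ with $|c|\leq\max|f|$;
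\item $\Sc\geq n(n-1)/\varepsilon^2$ at every point where $f\neq0$.
\end{enumerate}
Then for every filling $M$ of $(X,[g])$, the map $f$ has a continuous extension $F:\overline M\to\R^N$ with image in the open $3\varepsilon$-neighborhood of $f(X)$.
\end{theorem}

\noindent
Condition (a) is easy to test. Maximizing~\eqref{S} over $c$ shows that, wherever $\Sc>0$,
\begin{equation}\label{maxc}
\cS(f_e-c)\leq|df_e|^2+\frac{n-1}{n}\,\frac{(\Delta f_e)^2}{\Sc}\qquad\text{for all }c\in\R\,.
\end{equation}

\begin{corollary}\label{products}
Let $k\geq1$, let $B$ be a closed Riemannian $(n-k)$-manifold with $\Sc\geq n(n-1)$, and let $S^k(R)$ be the round sphere of radius $R>3$. For every metric on $X=B\times S^k(R)$ sufficiently $C^2$-close to the product metric, the projection $X\to S^k$ extends continuously over every filling. If $B$ is not null-cobordant, then there is no filling.
\end{corollary}

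\noindent
This applies to $\RP^2\times S^{n-2}$ for all $n\geq3$, and to $\CP^2\times S^{n-4}$ for all $n\geq5$. Both results are proved in Section~\ref{extsect}.

\subsection*{Balls and spheres}

Our main result is the following.

\begin{theorem}\label{ball}
Let $n\geq33$. There are a metric $g_0$ of positive scalar curvature on $S^n$, a smooth closed ball $\Sigma\subset S^n$, and a $C^2$-neighborhood $\mathcal U$ of $g_0|_\Sigma$ in the space of smooth metrics on $\Sigma$, with the following property. For no $g\in\mathcal U$ does $(\Sigma,[g])$ embed conformally in the conformal infinity of a Poincar\'e--Einstein manifold.
\end{theorem}

\begin{corollary}\label{every}
Every closed manifold $X$ of dimension $n\geq33$ has a nonempty $C^2$-open set of metrics whose conformal classes have no filling. Any metric can be moved into this set by changing it inside an arbitrarily small ball. If $X$ admits positive scalar curvature, and in particular if $X=S^n$, then the set contains metrics of positive scalar curvature.
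\end{corollary}

\noindent
Sections~\ref{surgsect} and~\ref{bordsect} prepare the geometric and topological ingredients, and the proofs are completed in Section~\ref{ballsect}.

\section{Separation}\label{sepsect}

We need two lemmas. Mean curvature always means the divergence of the specified unit normal. The first lemma identifies the $\cS$-curvature with the leading correction to the mean curvature of a regulating hypersurface. For $s\in C^\infty(X)$ and small $\eta>0$ put
\[
E(s,\eta)=\{(z,x)\,:\,0<x\leq\eta\, s(z)\}\,.
\]
This is a closed subset of $M$, bounded by a smooth graph over $\{s>0\}$.

\begin{lemma}\label{mean}
With respect to the normal pointing into $E(s,\eta)$, the boundary of $E(s,\eta)$ has mean curvature
\[
H=n-\tfrac n2\,\eta^2\,\cS(s)+o(\eta^2)\,,
\]
uniformly over $\{s>0\}$ as $\eta\to0$.
\end{lemma}

\begin{proof}
In the metric $dx^2+g_x$, the unit normal pointing out of $E(s,\eta)$ is
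\[
\nu=\frac{\partial_x-\eta\nabla^{g_x}s}{(1+\eta^2|ds|_{g_x}^2)^{1/2}}\,.
\]
The conformal transformation law for mean curvature gives $H=-x\operatorname{div}\nu+n\,\nu(x)$, with the divergence taken in $dx^2+g_x$. Along $x=\eta s$, Equation~\eqref{normal} gives
\[
\operatorname{div}\nu=-\eta\,(Js+\Delta s)+o(\eta)\,,\qquad \nu(x)=1-\tfrac12\eta^2|ds|^2+o(\eta^2)\,,
\]
with uniform errors. Now compare with~\eqref{S}.
\end{proof}

\begin{lemma}\label{second}
Let $\gamma:[0,\ell]\to M$, $\ell>0$, be a unit speed geodesic that realizes the distance between closed sets $P_0$ and $P_1$. Suppose that, near the corresponding endpoint, each $P_i$ is a smooth hypersurface or a smoothly bounded domain. Let $H_0$ and $H_1$ be the mean curvatures at the endpoints with respect to $-\dot\gamma(0)$ and $\dot\gamma(\ell)$. Then
\begin{enumerate}[(i)]
\item $H_0+H_1\leq2n\tanh(\ell/2)$;
\item if $H_0=0$, then $H_1\leq n\tanh\ell$.
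\end{enumerate}
If $P_0$ is instead a point, then
\begin{enumerate}[(i)]
\setcounter{enumi}{2}
\item $H_1\leq n\coth\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $e_1,\dots,e_n$ be parallel, orthonormal and normal to $\gamma$, and let $j$ be a function on $[0,\ell]$. Sum the second variation of length over the fields $je_i$, with the endpoints moving in the given hypersurfaces. Since $\Ric\geq-ng_+$, we get
\[
j(0)^2H_0+j(\ell)^2H_1\leq n\int_0^\ell\big(j'^2+j^2\big)\,dt\,.
\]
When $P_0$ is a point we require $j(0)=0$ and the first term is absent. The three claims follow by taking $j=\cosh(t-\ell/2)$, $j=\cosh t$ and $j=\sinh t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{separation}]
Fix $g\in\bm c$. For small $\delta>0$ put $s_\pm=\pm\sigma-\delta$ and $E_\pm=E(s_\pm,\eta)$. By~\eqref{S} we have $\cS(s_\pm)\leq1+C\delta$, with $C>0$ independent of $\delta$. Put $\kappa=1+2C\delta$. By Lemma~\ref{mean}, for all sufficiently small $\eta$ the boundaries of $E_\pm$ satisfy
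\begin{equation}\label{Hlower}
H\geq n\big(1-\tfrac12\kappa\eta^2\big)\,.
\end{equation}

The sets $E_+$ and $E_-$ have disjoint closures in $\overline M$. If two sequences in $M$ stay a bounded distance apart and one converges to a point of $X$, then by~\eqref{normal} the other converges to the same point. Hence $\ell=\dist(E_+,E_-)$ is positive and is realized by a geodesic. Lemma~\ref{second}(i) and~\eqref{Hlower} give
\[
\frac2{e^\ell+1}=1-\tanh(\ell/2)\leq\tfrac12\kappa\eta^2\,,\qquad\text{so}\qquad \eta^2e^\ell\geq\frac4\kappa-\eta^2\,.
\]
For small $\delta$, the points $(z,\eta s_+(z))$ and $(w,\eta s_-(w))$ lie in $E_+$ and $E_-$. Their distances from $p$ therefore add up to at least $\ell$. Letting $\eta\to0$ we obtain
\[
e^{b_z(p)+b_w(p)}\geq4\,s_+(z)\,s_-(w)/\kappa\,.
\]
Letting $\delta\to0$ proves (i).

For (ii), the closures of $Y$ and $E_+$ in $\overline M$ are disjoint once $\eta$ is small. As before, $\ell=\dist(Y,E_+)$ is positive and realized. Lemma~\ref{second}(ii) gives $\eta^2e^{2\ell}\geq4/\kappa-\eta^2$. Letting $\eta\to0$ and then $\delta\to0$, we find $e^{b_z(p)}\geq2\sigma(z)$ whenever $p\in Y$ and $\sigma(z)>0$.
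\end{proof}

\subsection{Example}

In the upper half space model of hyperbolic space, with the flat metric on the boundary,
\[
e^{b_z(y,x)}=\frac{|y-z|^2+x^2}{x}\,.
\]
The density $\sigma=z_1$ has $\cS=1$, and it extends smoothly to the conformal sphere. The horoball attached to $z$ is the Euclidean ball of radius $|z_1|$ tangent to the boundary at $z$. Thus $D_\pm$ are the two open half spaces bounded by the totally geodesic hyperplane $\{y_1=0\}$, and both parts of Theorem~\ref{separation} are sharp.

\section{Extension over a filling}\label{extsect}

Fix $g\in\bm c$ and its collar. We extend $x$ to all of $M$ by setting
\[
x(p)=x_0\exp\dist\big(p,\{x\leq x_0\}\big)
\]
outside $\{x\leq x_0\}$. For such a point $p$, let $\pi(p)\subset X$ be the set of $z$ for which $(z,x_0)$ is a nearest point to $p$ in $\{x\leq x_0\}$. For $p=(z,x)$ with $x\leq x_0$, put $\pi(p)=\{z\}$. The set $\pi(p)$ is nonempty and compact, and it depends upper semicontinuously on $p$.

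\begin{lemma}\label{depth}
If $z\in\pi(p)$, then $e^{b_z(p)}=x(p)$ and $\Sc(z)\leq4n(n-1)/x(p)^2$.
\end{lemma}

\begin{proof}
In the collar $|d\log x|_{g_+}=1$. So for small $\eta$ the distance from $p$ to $\{x\leq\eta\}=E(1,\eta)$ equals $\log(x(p)/\eta)$, and it is realized at $(z,\eta)$. This gives the first claim. Lemmas~\ref{mean} and~\ref{second}(iii) give
\[
n+\eta^2J(z)+o(\eta^2)\leq n\coth\log\big(x(p)/\eta\big)=n+\frac{2n\eta^2}{x(p)^2}+O(\eta^4)\,,
\]
which gives the second.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{extension}]
We first show that
\begin{equation}\label{diam}
|f(z)-f(w)|\leq2\varepsilon\qquad\text{whenever } z,w\in\pi(p)\,.
\end{equation}
We may assume that $f(z)\neq f(w)$. Then $f$ is nonzero at one of the two points, so (b) and Lemma~\ref{depth} give $x(p)\leq2\varepsilon$. Let $e$ be the unit vector in the direction of $f(z)-f(w)$, and put
\[
\sigma=f_e-\tfrac12\big(f_e(z)+f_e(w)\big)\,.
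\]
Then $\sigma(z)=-\sigma(w)=\frac12|f(z)-f(w)|$, and $\cS(\sigma)\leq1$ by (a). Theorem~\ref{separation}(i) and Lemma~\ref{depth} give $|f(z)-f(w)|^2\leq x(p)^2$. This proves~\eqref{diam}.

For each $p$ with $x(p)\geq x_0$, choose $z_p\in\pi(p)$. By~\eqref{diam} and upper semicontinuity, $p$ has a neighborhood $O_p\subset M$ such that $|f(z)-f(z_p)|<3\varepsilon$ for all $q\in O_p$ and $z\in\pi(q)$. Finitely many of these sets $O_{p_i}$, together with $O_0=\{0\leq x<x_0\}$, cover $\overline M$. Let $\chi_0,\chi_i$ be a subordinate partition of unity, and define
\[
F=\chi_0\,(f\circ\pi)+\sum_i\chi_i\,f(z_{p_i})\,.
\]
Here $\pi$ is the collar projection on $O_0$. The map $F$ is continuous and equals $f$ on $X$. If $z\in\pi(q)$, then $F(q)$ is a convex combination of points at distance less than $3\varepsilon$ from $f(z)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{products}]
Let $h:X\to S^k(R)\subset\R^{k+1}$ be the projection. In the product metric,
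\[
|dh_e|^2=1-h_e^2/R^2\,,\qquad\Delta h_e=-kh_e/R^2\,,\qquad\Sc\geq n(n-1)\,.
\]
By~\eqref{maxc},
\[
\cS(h_e-c)\leq1-\frac{h_e^2}{R^2}\Big(1-\frac{k^2}{n^2R^2}\Big)\leq1\,.
\]
Choose $\lambda<1<\varepsilon$ with $3\varepsilon<\lambda R$. Then $f=\lambda h$ satisfies (a) and (b) with strict inequalities, and so it satisfies them for all $C^2$-close metrics. The extension $F$ of Theorem~\ref{extension} omits the origin, and $F/|F|$ extends the projection. After smoothing this map, the preimage of a regular value is a compact manifold with boundary $B$.
\end{proof}

\subsection{Example}

Give $\RP^2$ curvature one, and let $S^1_\beta$ be the circle of length $\beta$. For $\beta\leq2\pi/\sqrt3$, the AdS--Schwarzschild metric~\cite{HP} fills $S^2\times S^1_\beta$. The antipodal map of $S^2$ acts freely on it, so $\RP^2\times S^1_\beta$ has a filling. After rescaling, Corollary~\ref{products} shows that $\RP^2\times S^1_\beta$ has no filling when $\beta>6\sqrt3\,\pi$. So the existence of a filling can be lost along a path of metrics of positive scalar curvature.

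\begin{remark}
The obstructions in~\cite{GH,GHS} rest on the fact that a filling of a positive conformal class has a compactification with positive scalar curvature and totally geodesic boundary~\cite{Qing}. That condition does not detect the products in Corollary~\ref{products}, since each is the totally geodesic boundary of the product of $B$ with a hemisphere.
\end{remark}

\section{Surgery}\label{surgsect}

In this section we fix $n$, a number $\varepsilon>0$ and an open set $U_0\subset\R^N$. For a metric $g$ and a smooth map $f$ to $U_0$, on a manifold of any dimension, put
\[
T(g,f)=\Sc^g-2\,|\Delta^gf|^2-n(n-1)/\varepsilon^2\,.
\]

\begin{definition}
The pair $(g,f)$ is \emph{thin} if $|df|_g<\frac14$ and $T(g,f)>0$ everywhere. Here $|df|_g$ is the Hilbert--Schmidt norm.
\end{definition}

\noindent
By~\eqref{maxc}, a thin pair on an $n$-manifold satisfies
\begin{equation}\label{thin}
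\cS(f_e-c)\leq\tfrac1{16}+\tfrac12<1\quad\text{for all $e$ and $c$}\,,\qquad \Sc>n(n-1)/\varepsilon^2\,.
\end{equation}
We show that thinness survives surgeries of codimension at least three. The construction is that of Gromov and Lawson~\cite{GrL}, with the map carried along.

\begin{lemma}\label{tube}
Let $S$ be a compact submanifold of codimension $q\geq3$ in a Riemannian manifold, and let $f$ be a smooth map with $|df|<\frac14$ near $S$. If $S$ has boundary, assume that all the data are products near it. Let $g_r$ be the metric induced on the tube of radius $r$ about $S$, and $H$ the mean curvature of this tube with respect to $\partial_r$. Then $H=O(1/r)$ and $\Delta^{g_r}f=O(1/r)$, and for small $r$
\[
T(g_r,f)\geq r^{-2}\,.
\]
\end{lemma}

\begin{proof}
The tube has $q-1$ principal curvatures equal to $1/r+O(1)$, and the others are $O(1)$. So $H=(q-1)/r+O(1)$, and the Gauss equation gives $\Sc^{g_r}=(q-1)(q-2)/r^2+O(1/r)$. Also $\Delta^{g_r}f=-H\,\partial_rf+O(1)$. Hence
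\[
r^2\,T(g_r,f)\geq(q-1)\Big(q-2-\frac{q-1}8\Big)+O(r)\geq\frac32+O(r)\,.\qedhere
\]
\end{proof}

\begin{proposition}\label{surgery}
Let $X'$ be obtained from a closed $n$-manifold $X$ by surgery on a framed sphere $S$ of codimension $q\geq3$. Let $W$ be the trace of the surgery, and let $\Phi:W\to U_0$ be continuous. Suppose that $(g,f)$ is a thin pair on $X$ with $f$ homotopic in $U_0$ to $\Phi|_X$. Then $X'$ has a thin pair $(g',f')$ with $f'$ homotopic in $U_0$ to $\Phi|_{X'}$. It can be chosen to agree with $(g,f)$ outside any given neighborhood of $S$.
\end{proposition}

\begin{proof}
We first prepare the handle $D^{n-q+1}\times D^q$, which is attached along a neighborhood of $S$. After a homotopy, $\Phi$ is smooth on the handle and is the product extension of $f$ on a collar of the attaching region. Choose a metric on the handle that is the product extension of $g$ on this collar. Multiply it by a function that is at least $1$, equals $1$ on a smaller collar, and is very large outside the original collar. We then have $|d\Phi|<\frac14$ near the core disc. By Lemma~\ref{tube}, for every small $\rho$ the tube of radius $\rho$ about the core disc, with the restriction of $\Phi$, is thin. Near its boundary this tube is the cylinder $ds^2+g_\rho$, where $g_\rho$ is the metric of the tube of radius $\rho$ about $S$ in $X$. On this cylinder the map is $f$, independent of $s$.

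It remains to bend $X\setminus S$ into the same cylinder, for some arbitrarily small $\rho$. Near $S$ write $g=dr^2+g_r$ for $0<r\leq r_0$, with $r_0$ so small that Lemma~\ref{tube} applies. Given a function $r(s)$ with values in $(0,r_0]$ and $0\leq\dot r\leq1$, put
\[
\bar g=ds^2+g_{r(s)}\,,\qquad\bar f=f(r(s),\,\cdot\,)\,,\qquad a=1-\dot r^2\,.
\]
Then $|d\bar f|_{\bar g}\leq|df|_g$. If $A$ is the second fundamental form of the tubes, then
\[
\Sc^g=\Sc^{g_r}-2\partial_rH-H^2-|A|^2\,,\qquad\Delta^gf=\partial_r^2f+H\partial_rf+\Delta^{g_r}f\,.
\]
The same formul\ae\ apply to $\bar g$, with $A$ replaced by $\dot rA$ and $\partial_r$ by $\partial_s$. They give
\begin{align*}
\Sc^{\bar g}&=(1-a)\Sc^g+a\Sc^{g_r}-2\ddot rH\,,\\
\Delta^{\bar g}\bar f&=(1-a)\Delta^gf+a\,\Delta^{g_r}f+\ddot r\,\partial_rf\,.
\end{align*}
Let $T_0=\min_XT(g,f)>0$. By Lemma~\ref{tube} and the convexity of $|\cdot|^2$, there is a constant $C\geq1$, independent of the function $r(s)$, such that
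\begin{equation}\label{bend}
T(\bar g,\bar f)\geq(1-a)\,T_0+\frac a{r^2}-\frac{C\,|\ddot r|}{r}\qquad\text{whenever }|\ddot r|\leq\frac1r\,.
\end{equation}

Let $\chi(r)\in[0,1]$ be smooth, equal to $1$ for $r\leq r_0/2$ and to $0$ near $r_0$. For small $r_1>0$ put $\alpha(r)=\chi(r)(r_1/r)^{1/C}$, and solve
\[
\ddot r=-\tfrac12\alpha'(r)\,,\qquad r(0)=r_1\,,\qquad\dot r(0)=0\,.
\]
Then $a=\alpha(r)$. So $r$ increases to $r_0$ in finite time, and $\dot r=1$ near $r_0$, where $(\bar g,\bar f)$ agrees with $(g,f)$. Where $r\leq r_0/2$ we have $\ddot r=a/(2Cr)$, and~\eqref{bend} gives
\[
T(\bar g,\bar f)\geq(1-a)T_0+\frac a{2r^2}>0\,.
\]
Where $r\geq r_0/2$, both $a$ and $\ddot r$ tend uniformly to zero with $r_1$. So $T(\bar g,\bar f)>0$ there too if $r_1$ is small.

Finally we make $r$ constant near $s=0$. For small $\delta$, choose a smooth $\beta:[0,\delta]\to[0,1]$ that vanishes near $0$, equals $1$ near $\delta$, and satisfies $0\leq s\beta'\leq\frac12$. Replace $\dot r$ by $\beta\dot r$ on $[0,\delta]$, leaving $r$ unchanged for $s\geq\delta$. As $\delta\to0$, the new function satisfies, on $[0,\delta]$,
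\[
r=r_1+o(1)\,,\qquad a=1+o(1)\,,\qquad0\leq\ddot r\leq\frac{3+o(1)}{4Cr_1}\,.
\]
By~\eqref{bend}, $T(\bar g,\bar f)\geq(\frac14+o(1))r_1^{-2}>0$ there. Near $s=0$ the function $r$ is a constant $\rho$, which can be made as small as we please. Gluing in the tube of radius $\rho$ about the core disc gives a thin pair on $X'$. Its map is the restriction of $\Phi$ to a copy of $X'$, up to homotopy, as required.
\end{proof}

\section{A spherical bordism class}\label{bordsect}

A product $B\times S^k$, mapped through its second factor, is thin when $B$ is small and has positive scalar curvature and $S^k$ is large. To pass from such a product to a sphere by surgery we need a spin bordism. To obstruct all fillings, the class must survive in oriented bordism. The following proposition arranges both.

\begin{proposition}\label{bordism}
Let $n\geq33$ and $k=n-16$. There are a finite $(k-1)$-connected complex $K$, maps $\iota:S^k\to K$ and $f_0:S^n\to K$, and a closed simply connected spin $16$-manifold $B$ admitting positive scalar curvature, such that
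\begin{enumerate}[(i)]
\item $[S^n,f_0]=[B\times S^k,\iota\circ\mathrm{pr}_2]$ in $\Omega_n^{\mathrm{Spin}}(K)$;
\item $[S^n,f_0]$ is nonzero in the reduced group $\widetilde\Omega_n^{SO}(K)$.
\end{enumerate}
\end{proposition}

We use the following published results. Here $BP$ is the Brown--Peterson spectrum at the prime $3$, so $BP_*=\Z_{(3)}[v_1,v_2,\dots]$ with $|v_1|=4$ and $|v_2|=16$.
\begin{enumerate}[(1)]
\item There is a finite spectrum $V=V(1)$, with one cell in each of the dimensions $0,1,5,6$, whose homotopy groups are finite $3$-groups. The inclusion $i$ of the bottom cell satisfies $3i=0$ and identifies $BP_*V$ with $BP_*/(3,v_1)$. See~\cite{Adams,Smith,Toda,Ravenel}.
\item The map $M\mathrm{Spin}\to MSO$ is an equivalence at the prime $3$. The spectrum $MSO_{(3)}$ is a wedge of suspensions of $BP$, and its homotopy ring is polynomial on one generator in each degree $4,8,12,\dots$. See~\cite{BP,Stong}.
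\item A closed simply connected spin $16$-manifold with $\widehat A=0$ admits positive scalar curvature~\cite{Stolz}.
\end{enumerate}
The next lemma is well known, and we include its short proof.

\begin{lemma}\label{vtwo}
There is a class $v\in\pi_{16}V$ whose Hurewicz image in $BP_{16}V$ is $v_2$.
\end{lemma}

\begin{proof}
We use the Adams--Novikov spectral sequence of $V$; see~\cite{Ravenel}. The element $v_2$ is invariant modulo $(3,v_1)$, so it lies in $E_2^{0,16}$. For $r\geq2$, the differential $d_r$ sends it to bidegree $(r,15+r)$. The reduced cobar complex in bidegree $(s,t)$ vanishes unless $4$ divides $t$ and $t\geq4s$. So only $r=5$ needs attention. In bidegree $(5,20)$ the complex is spanned by $[t_1|t_1|t_1|t_1|t_1]$. Since $t_1$ is primitive, this element is $\pm\frac12$ times the coboundary of $[t_1^2|t_1|t_1|t_1]$. Hence $v_2$ is a permanent cycle.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{bordism}]
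By (2), $MSO_{(3)}$ is the wedge of one copy of $BP$ with suspensions $\Sigma^dBP$ having $d\geq8$. Together with (1), this has three consequences:
\begin{itemize}
\item the map $\Omega_*^{\mathrm{Spin}}\to M\mathrm{Spin}_*V=MSO_*V$, $[B]\mapsto[B]\cdot i$, is onto;
\item $M\mathrm{Spin}_4V=BP_4V=0$;
\item the Hurewicz image $h(v)\in MSO_{16}V$ is nonzero, because it projects to a unit multiple of $v_2$ in the bottom summand.
\end{itemize}
Write $h(v)=[B']\cdot i$ with $B'$ spin. Let $Z$ be a K3 surface. Then $[Z]\cdot i=0$ and $\widehat A(Z^4)=16$. The class
\[
16\,[B']-\widehat A(B')\,[Z^4]\in\Omega_{16}^{\mathrm{Spin}}
\]
has vanishing $\widehat A$-genus. Its product with $i$ is $16\,h(v)=h(v)$, since $3i=0$. By surgery it has a connected, simply connected representative $B$, and by (3) this admits positive scalar curvature.

Since $k\geq17$, the Freudenthal theorem gives a $(k-1)$-connected finite complex $K$ with suspension spectrum $\Sigma^kV$. Let $\iota$ be its bottom cell. Since $n\leq2k-1$, the same theorem shows that $\pi_nK\to\pi_{16}V$ is onto. Let $f_0$ be a preimage of $v$. The two classes in (i) have reduced parts $h(v)$ and $[B]\cdot i$, which agree, and both underlying manifolds are spin boundaries. This proves (i), and (ii) holds because $h(v)\neq0$.
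\end{proof}

\section{Balls and spheres}\label{ballsect}

Fix $n\geq33$ and the data of Proposition~\ref{bordism}. Realize $K$ as a polyhedron in some $\R^N$ with $0\in K$. Choose $\varepsilon>0$ so small that the open $4\varepsilon$-neighborhood $U$ of $K$ has a retraction $\varrho:U\to K$. Let $U_0$ be the open $\varepsilon$-neighborhood of $K$. Thinness refers to these choices.

\begin{lemma}\label{thinsphere}
There is $\rho>0$ with the following property. For every $L>0$ there is a thin pair $(g_0,f)$ on $S^n$, together with a decomposition
\[
S^n=\Sigma_0\,\cup\,\big(S^{n-1}\times[0,L]\big)\,\cup\,\Sigma_1
\]
into a ball, a cylinder and a ball, such that $g_0$ is the product metric of $S^{n-1}(\rho)\times[0,L]$ on the cylinder, $f=0$ outside $\Sigma_0$, and $[S^n,\varrho\circ f]\neq0$ in $\widetilde\Omega^{SO}_n(K)$.
\end{lemma}

\begin{proof}
Approximate $\iota$ by a smooth map $S^k\to U_0$, and compose it with the projection $B\times S^k\to S^k$. Give $S^k$ a round metric so large that this map has differential of norm less than $\frac14$. Then scale down a metric of positive scalar curvature on $B$ until $T>0$. This is a thin pair on $B\times S^k$.

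By Proposition~\ref{bordism}(i) there is a spin bordism $W$ from $B\times S^k$ to $S^n$, with a map to $K$ extending the given maps. As in~\cite{GrL}, we make $W$ two-connected by interior surgeries on circles and two-spheres. The map extends over these surgeries because $K$ is two-connected. The pair $(W,S^n)$ is now two-connected, so $W$ can be built on $S^n$ with handles of index at least three. Dually, $W$ is the trace of a sequence of surgeries of codimension at least three, starting from $B\times S^k$. Repeated use of Proposition~\ref{surgery} gives a thin pair on $S^n$ whose map is homotopic to $f_0$.

Now take a second $n$-sphere, made of a round cylinder $S^{n-1}(\rho)\times[0,L]$ and two smooth convex caps. If $\rho$ is small and the caps are scaled with it, then this sphere with the constant map $0$ is thin, for every $L$. Form the connected sum of the two spheres at a point inside the first cap, using Proposition~\ref{surgery} with $q=n$. This is possible because $U_0$ is connected, and it does not change the bordism class. The resulting pair has the stated form, with $\Sigma_1$ the second cap.
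\end{proof}

\begin{proof}[Proof of Theorem~\ref{ball}]
Let $b=\sup_{y\in U_0}|y|$. Fix a smooth function $\chi:[0,1]\to[0,1]$ equal to $1$ near $0$ and to $0$ near $1$. Take $(g_0,f)$ from Lemma~\ref{thinsphere}, and let $\Sigma$ be the union of $\Sigma_0$ and the cylinder. Define $\tau$ on $\Sigma$ by $\tau=1$ on $\Sigma_0$ and $\tau=\chi(s/L)$ on the cylinder, where $s\in[0,L]$. On the cylinder $J>0$, so
\[
\cS(\tau)\leq\tau'^2-\tfrac2n\,\tau\tau''\leq C/L^2\,,
\]
with $C$ depending only on $\chi$. Fix $L$ with $b^2C/L^2<1$. Let $\mathcal U$ be the set of metrics $g$ on $\Sigma$ such that $(g,f)$ is thin and $b^2\cS(\tau)<1$ on the cylinder. This is a $C^2$-neighborhood of $g_0|_\Sigma$.

Suppose that $g\in\mathcal U$, and that $(\Sigma,[g])$ embeds conformally in the conformal infinity $(X,\bm c)$ of a Poincar\'e--Einstein manifold $M$. If $M$ is not orientable, we replace it by its orientation cover, to which the ball $\Sigma$ lifts. So we may assume that $M$ is oriented. Extend $g$ to a metric in $\bm c$, and extend $f$ and $\tau$ smoothly by zero. For $\delta>0$ put
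\[
\tau_\delta=\frac{\tau+\delta}{1+\delta}\,,\qquad\widehat g=\frac g{\tau_\delta^2}\in\bm c\,.
\]
As $\delta\to0$ we have $\cS(\tau_\delta)\to\cS(\tau)$ uniformly on $X$, where both are computed with $g$. Outside $\Sigma$ we have $\cS(\tau)=0$. So we may fix $\delta$ such that $b^2\cS(\tau_\delta)\leq1$ on $X\setminus\Sigma_0$.

We check the hypotheses of Theorem~\ref{extension} for $(\widehat g,f)$. On $\Sigma_0$ we have $\widehat g=g$, and both (a) and (b) follow from~\eqref{thin}. Outside $\Sigma_0$ we have $f=0$, so (b) is vacuous. There $[\widehat g\,;f_e-c]=[g\,;-c\tau_\delta]$, and this density has $\cS$-curvature $c^2\cS(\tau_\delta)$. For $|c|\leq b$ this is at most $1$, so (a) holds.

Theorem~\ref{extension} now extends $f$ to a continuous map $F:\overline M\to U$. Hence $\varrho\circ F$ is an oriented null-bordism of $(X,\varrho\circ f)$. On the other hand, $f$ vanishes outside the ball $\Sigma_0$. So $(X,\varrho\circ f)$ is the connected sum of $(S^n,\varrho\circ f)$ and a manifold with a constant map. Its reduced bordism class is therefore $\pm[S^n,\varrho\circ f]$, which is nonzero by Lemma~\ref{thinsphere}. This is a contradiction.
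\end{proof}

\begin{proof}[Proof of Corollary~\ref{every}]
Consider the metrics on $X$ whose pullback by some smooth embedding $\Sigma\to X$ lies in $\mathcal U$. They form a $C^2$-open set, and by Theorem~\ref{ball} none of their conformal classes has a filling. Given any metric and any ball in $X$, we may embed $\Sigma$ in the interior of that ball, and change the metric there so that it restricts to $g_0$ on $\Sigma$. If $X$ has positive scalar curvature, we instead take its Gromov--Lawson connected sum with $(S^n,g_0)$ at an interior point of $\Sigma_1$.
\end{proof}

\end{document}
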